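\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{notation}{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cd}{\widehat{\C}}
\newcommand{\cB}{\overline{B}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}

\title{\bf THE GROWTH OF THE ENTROPY OF ENTIRE AND MEROMORPHIC FUNCTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We combine the Poisson--Jensen formula with the growth of area under iteration to determine the topological entropy $h(r)$ of an entire function on the set of orbits that stay in $|z|\le r$. If $d(r)$ is the mean number of solutions of $f(z)=e^{i\theta}z$ in this disc, then
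\[
 d(re^{-\delta})-C\delta^{-2}\le e^{h(r)}\le d(re^{\delta})+C\delta^{-2}\qquad(r>0,\ 0<\delta\le1)
\]
with an absolute constant $C$. For meromorphic functions the lower bound holds with a factor $1/2$, which is optimal. It follows that the entropy determines the order of growth. Moreover, every transcendental entire or meromorphic function has a mixing invariant measure of infinite entropy whose support is the Julia set.
\end{abstract}

\section{Introduction}

Throughout, $f$ is a non-constant meromorphic function in $\C$. If $Y\subseteq\C$ is compact and invariant, i.e.\ $f(Y)\subseteq Y$, then $h(f|_Y)$ denotes the usual topological entropy \cite{Walters}, with $h(f|_\emptyset):=0$. We first introduce the two quantities that will be compared.

\begin{notation}
$B(x,r)$ is the open disc with centre $x$ and radius $r$, $\cD=\cB(0,1)$, and $\sigma_r$ is normalized arc length on $|z|=r$. Solutions of equations are counted with multiplicity. We write $n(r,w)$ for the number of solutions of $f(z)=w$ in $\cB(0,r)$ and $T(r,f)$ for the Nevanlinna characteristic \cite{Hayman}. Let $f=p/q$ with entire $p,q$ without common zeros, and put
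\[
 u=\log\max(|p|,|zq|),\quad u_0=\tfrac12\log(|p|^2+|q|^2),\quad
 p_w=\frac{p-wq}{\sqrt{1+|w|^2}},\quad p_\infty=q .
\]
For compact $X\subseteq\C$ let $X_n=\{z: f^j(z)\in X \text{ for } 0\le j\le n\}$ and $K(X)=\bigcap_n X_n$. These sets are compact, and $K(X)$ is invariant.
\end{notation}

\begin{definition}
Let $K_r=K(\cB(0,r))$. The {\bf entropy} and the {\bf mean degree} of $f$ in $\cB(0,r)$ are
\[
 h(r):=h(f|_{K_r}),\qquad
 d(r):=\frac1{2\pi}\int_0^{2\pi}\#\{z\in\cB(0,r): f(z)=e^{i\theta}z\}\,d\theta .
\]
\end{definition}

Both functions are non-decreasing. For a polynomial of degree at least $2$ and large $r$, the mean degree is the degree.

\begin{proposition}[Properties of the counting functions]\label{basic}\
\begin{enumerate}
\item[(a)] $d(r)=\omega(\cB(0,r))$, where $\omega=\frac1{2\pi}\Delta u$.
\item[(b)] $\int_1^r d(t)\,dt/t=T(r,f)+O(\log r)$ as $r\to\infty$. Hence $d(r)\ge T(r,f)/\log r-O(1)$, and $d(r)\to\infty$ if $f$ is transcendental.
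\item[(c)] $\sup_w n(r,w)\le T(er,f)+O(1)$ for $r\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take the Laplacian of $u=\frac1{2\pi}\int_0^{2\pi}\log|p-e^{i\theta}zq|\,d\theta$. Part (b) follows from Jensen's formula, because $\int u_0\,d\sigma_r=T(r,f)+O(1)$ and $|u-u_0|\le 1+\bigl|\log|z|\bigr|$. Jensen's formula also gives $n(r,w)\le\int u_0\,d\sigma_{er}-\int\log|p_w|\,d\sigma_1$. Fix $z_1,z_2\in B(0,1)$ with $f(z_1)\ne f(z_2)$. Uniformly in $w$, the subharmonic function $\log|p_w|$ is bounded above on $\cD$ and bounded below at one of $z_1,z_2$. So its mean on the unit circle is bounded below, and (c) follows.
\end{proof}

A rational map has entropy $\log\deg f$ \cite{MP,Gromov,Lyubich}. Wendt \cite{Wendt} and, independently, Benini, Forn{\ae}ss and Peters \cite{BFP} proved that transcendental entire functions have infinite entropy. Their proofs give $h(r)\to\infty$, but no rate. Lacunary examples in which the entropy grows arbitrarily slowly or fast are given in \cite{ABFP1}. Ergodic measures of positive entropy always exist \cite{CF}. Arosio, Benini, Forn{\ae}ss and Peters \cite{ABFP2} recently constructed mixing measures of infinite entropy for three classes of entire functions, and they ask whether an ergodic measure of infinite entropy always exists.

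Theorem \ref{main} extends the formula $h=\log\deg f$ to every entire function and every disc $\cB(0,r)$, and gives a sharp lower bound in the presence of poles. Corollary \ref{measure} answers the question of \cite{ABFP2}.

\section{Entropy and the growth of area}

\begin{notation}
For compact $X\subseteq\C$ and $\phi:X\to[0,\infty]$ put
\[
 \LL_X\phi(w)=\sum_{z\in X,\ f(z)=w}\phi(z)\qquad(w\in X).
\]
Integrating with respect to area, we set
\[
 V_n(X)=\int_X\LL_X^n1=\int_{X_n}|(f^n)'|^2,\qquad
 \Lambda(X)=\limsup_{n\to\infty}V_n(X)^{1/n},
\]
and $\Lambda(r)=\Lambda(\cB(0,r))$.
\end{notation}

The next proposition localizes the arguments of Misiurewicz and Przytycki \cite{MP} (compare \cite{BFP}) and of Gromov \cite{Gromov}.

\begin{proposition}\label{area}
Let $X\subseteq\C$ be compact.
\begin{enumerate}
\item[(a)] $\Lambda(X)\le\exp h(f|_{K(X)})$.
\item[(b)] If $Y$ is a compact invariant subset of the interior of $X$, then $\exp h(f|_Y)\le\max(1,\Lambda(X))$.
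\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may assume $K(X)\neq\emptyset$, since otherwise $X_n=\emptyset$ for large $n$. Let $Q\ge1$ bound both $|f'|$ on $X_1$ and the number of preimages in $X$ of any point. Fix $0<\alpha<1$ and put $\gamma=Q^{-1/\alpha}$. Choose $\epsilon>0$ such that $f$ is injective on $\cB(x,\epsilon)$ whenever $x\in X_1$ and $|f'(x)|\ge\gamma$.

Call $x\in X_n$ good if $|f'(f^j(x))|<\gamma$ for at most $\alpha n$ indices $j<n$. At all other points of $X_n$ we have $|(f^n)'|\le\gamma^{\alpha n}Q^n=1$. Let $F_n$ be a maximal $(n,\epsilon)$-separated set of good points. Given $x\in F_n$ and $w\in X$, at most $Q^{\alpha n}$ points $z\in X_n$ satisfy $f^n(z)=w$ and $|f^j(z)-f^j(x)|\le\epsilon$ for all $j<n$, as one sees by choosing the orbit of $z$ backwards from $w$. Thus
\[
 V_n(X)\le\operatorname{area}(X)\,(1+Q^{\alpha n}|F_n|).
\]

Fix $\ell\in\N$ and cover $K(X)$ by the least possible number $N_\ell$ of sets
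$\{z\in X_\ell:|f^j(z)-f^j(x)|<\epsilon/2 \text{ for } j<\ell\}$ with $x\in K(X)$. By compactness they cover $X_k$ for some $k\ge\ell$. For $z\in F_n$ and each $i$ with $i\ell\le n-k$, record one of these sets containing $f^{i\ell}(z)$. For each $j$ with $n-k<j<n$, record a set containing $f^j(z)$ from a fixed finite cover of $X$ of mesh at most $\epsilon$. Different points of $F_n$ have different records, so $|F_n|=O(N_\ell^{n/\ell})$. Hence $\Lambda(X)\le Q^\alpha N_\ell^{1/\ell}$. Let $\ell\to\infty$ and then $\alpha\to0$.

(b) Let $\Omega$ be the interior of $X$. The set of $(z_0,\dots,z_n)\in\Omega^{n+1}$ with $z_{j+1}=f(z_j)$ for all $j<n$ is a closed complex curve in $\Omega^{n+1}$ of area at most $\sum_{j\le n}V_j(X)$. Let $0<\epsilon<\operatorname{dist}(Y,\partial\Omega)$. The orbits of an $(n+1,\epsilon)$-separated subset of $Y$ are the centres of disjoint balls of radius $\epsilon/2$ in $\Omega^{n+1}$. By Lelong's inequality the curve has area at least $\pi\epsilon^2/4$ in each ball, and (b) follows.
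\end{proof}

\section{Green potentials and the Poisson--Jensen formula}

The goal of this section is Proposition \ref{key}, which estimates $\Lambda(r)$. Some values have far more or far fewer than $d(r)$ preimages, and orbits may visit them often. We control these values by Green potentials of small mass, and show that this control survives iteration.

\begin{notation}
Fix $0<\delta\le\eta\le\frac12$ and $a\in\cd$. Put $R=e^{2\eta}$ and $\LL=\LL_{\cD}$. With the chordal metric $[y,w]=|y-w|/\sqrt{(1+|y|^2)(1+|w|^2)}$ let
\[
 \kappa(y,w)=-\log[y,w]\ge0,\qquad m(s,w)=\int\kappa(f,w)\,d\sigma_s .
\]
Note that $\kappa(f,w)=u_0-\log|p_w|$, and that $|u-u_0|\le2$ for $1/e\le|z|\le e$. Put
\[
 S=d(R)+\eta^{-2},\qquad M=\max\{m(R,a),\,100S\}.
\]
Let $P[\,\cdot\,]$ be the Poisson integral of $B(0,R)$ and $H=P[\kappa(f,a)]$. By Harnack's inequality,
\begin{equation}\label{harnack}
 \tfrac{\eta}{3}\,m(R,a)\le H\le\tfrac3\eta\,m(R,a)\quad\text{on }\cB(0,e^\eta).
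\end{equation}
Let $G(z,y)=\log\bigl|\frac{R^2-\bar yz}{R(z-y)}\bigr|$ be the Green function of $B(0,R)$, and $G\nu=\int_{B(0,R)}G(\cdot,y)\,d\nu(y)$ for a positive measure $\nu$. Then
\begin{equation}\label{mean}
 \int G\nu\,d\sigma_s\le\nu(B(0,R))\log(R/s)\qquad(0<s<R).
\end{equation}
Finally, $\PP(t)$ is the set of all $G\nu$ with $\nu$ a positive measure on $\cB(0,e^\eta)$ of mass at most $t$.
\end{notation}

\begin{lemma}\label{kernel}
Let $\nu$ be a positive measure on $\cd$ of mass at most $t$, and let $v\in\PP(t)$ be the Green potential of its restriction to $\cB(0,e^\eta)$. Then $\int\kappa(y,w)\,d\nu(y)\le 2t/\eta+v(w)$ for $w\in\cD$.
\end{lemma}

\begin{proof}
If $|y|>e^\eta$, then $[y,w]\ge(1-e^{-\eta})/2\ge\eta/4$. If $|y|\le e^\eta$, then $|R^2-\bar yw|/R\ge R-1\ge2\eta$, so $\kappa(y,w)\le G(w,y)+\log(4/\eta)$. Now use $\log(4/\eta)\le2/\eta$.
\end{proof}

The next lemma is a form of Nevanlinna's first main theorem. The principle that push-forward does not increase the mass of a Laplacian is familiar from the work of Dinh and Sibony \cite{DS}.

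\begin{lemma}\label{push}
Let $v\in\PP(t)$.
\begin{enumerate}
\item[(a)] There is $v'\in\PP(t)$ with $\LL\min(1,v)\le n(R,a)+5Mt/\eta+v'$ on $\cD$.
\item[(b)] If $n(R,a)=0$, there is $v'\in\PP(t)$ with $\LL v\le5Mt/\eta+v'$ on $\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_w(y)=\sum_{|z|<R,\,f(z)=w}G(z,y)$. The Poisson--Jensen formula for $p_w$ reads
\[
 N_w=P[u_0]-u_0-P[\kappa(f,w)]+\kappa(f,w).
\]
Using it for $w$ and for $a$, together with $\kappa\ge0$, we obtain
\begin{equation}\label{fmt}
 N_w\le N_a+H+\kappa(f,w)\quad\text{in }B(0,R).
\end{equation}

Let $v=G\nu$. By the Riesz decomposition theorem \cite{Ransford}, $\min(1,v)=G\tilde\nu$ for a positive measure $\tilde\nu$. The two potentials agree near $|z|=R$. So $\tilde\nu$ has compact support in $B(0,R)$, and every harmonic function has the same integral for $\tilde\nu$ as for $\nu$. In particular $\tilde\nu$ has mass at most $t$, and $\int H\,d\tilde\nu\le3Mt/\eta$ by \eqref{harnack}.

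Integrate \eqref{fmt} with respect to $\tilde\nu$. The left side gives at least $\LL\min(1,v)(w)$, and $\int N_a\,d\tilde\nu\le n(R,a)$ because $G\tilde\nu\le1$. The last term is at most $2t/\eta+v'(w)$, by Lemma \ref{kernel} for $f_*\tilde\nu$. This proves (a). In (b) we have $N_a=0$, and we integrate with respect to $\nu$ instead.
\end{proof}

The number $M$ can be arbitrarily large compared with $d(R)$. This does no harm, because the potentials in the next lemma have mass proportional to $1/M$.

\begin{lemma}\label{count}
Let $t_0=300S/M$ and $t_1=12/(\eta M)$. There are $v_0\in\PP(t_0)$ and $v_1\in\PP(t_1)$, with $v_1=0$ if $a=\infty$, such that
\[
 d(e^{-\delta})-\frac9{\delta\eta}-\frac{v_0(w)}\delta\ \le\ n(1,w)\ \le\ d(e^{\delta})+\frac9{\delta\eta}+\frac{v_0(w)}\delta
\]
for all $w\in\cD$ with $v_1(w)<1$.
\end{lemma}

\begin{proof}
We shall find $v_1$ and a measure $\nu$ on $\cd$ of mass at most $t_0$ such that
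\begin{equation}\label{osc}
 |m(e^{\pm\delta},w)-m(1,w)|\le2+\int\kappa(y,w)\,d\nu(y)\quad\text{if }v_1(w)<1 .
\end{equation}
This suffices. Indeed, for $s=e^{\pm\delta}$ Jensen's formula gives
\[
 \int_1^s\bigl(n(x,w)-d(x)\bigr)\frac{dx}x=\int\bigl(u_0-u-\kappa(f,w)\bigr)\,d(\sigma_s-\sigma_1).
\]
By \eqref{osc}, Lemma \ref{kernel} and $t_0\le3$, the modulus of this is at most $6+6/\eta+v_0(w)\le9/\eta+v_0(w)$ for some $v_0\in\PP(t_0)$. The lemma follows since $n(\cdot,w)$ and $d$ are non-decreasing.

Let $\sigma=\sigma_{e^{-\delta}}+\sigma_1+\sigma_{e^\delta}$. If $M=100S$, then $t_0=3$, and \eqref{osc} holds with $\nu=f_*\sigma$ and $v_1=0$.

Otherwise $M=m(R,a)$. Put $L=\eta M/6\ge16/\eta$, and let $E$ be the set of points on the three circles where $\kappa(f,a)<L$. We have $u=P[u]-G\omega$ and $\log|p_a|\le P[\log|p_a|]$. Together with \eqref{harnack} this gives, on the three circles,
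\[
 \kappa(f,a)\ge H-G\omega-4\ge 2L-G\omega-4 .
\]
So $G\omega\ge L/2$ on $E$. By \eqref{mean}, $\int G\omega\,d\sigma\le9\eta\,d(R)$, and hence $\sigma(E)\le108S/M$. Let $\nu$ be the sum of $f_*(\sigma|_E)$ and a point mass $\sigma(E)$ at $a$. Its mass is at most $t_0$.

By Lemma \ref{kernel}, $\kappa(a,\cdot)\le2/\eta+v$ on $\cD$, where $v\in\PP(1)$, and $v=0$ if $a=\infty$. Put $v_1=2v/L\in\PP(t_1)$. If $v_1(w)<1$, then $\kappa(a,w)\le L-1$. At points of the three circles outside $E$ we then have $[f,a]\le[a,w]/e$, so $|\kappa(f,w)-\kappa(a,w)|\le1$ by the triangle inequality. Therefore, for each of the three radii $s$,
\[
 |m(s,w)-\kappa(a,w)|\le1+\int_E\bigl(\kappa(f,w)+\kappa(a,w)\bigr)\,d\sigma_s ,
\]
which implies \eqref{osc}.
\end{proof}

\begin{proposition}\label{key}
Let $C_0=4000$, $r>0$, $0<\delta\le\eta\le\frac12$, $R=re^{2\eta}$ and $\lambda\ge C_0/(\delta\eta)$. Put
\[
 \mathcal E=\frac{C_0}{\delta\eta}\Bigl(1+\frac{d(R)}\lambda\Bigr).
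\]
\begin{enumerate}
\item[(a)] If $\lambda\le d(re^{-\delta})-n(R,a)-\mathcal E$ for some $a\in\cd$, then $\Lambda(r)\ge\lambda$.
\item[(b)] If $f$ is entire and $\lambda\ge d(re^\delta)+\mathcal E$, then $\Lambda(r)\le\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $f$ by $f(rz)/r$ and $a$ by $a/r$, we may assume $r=1$. In (b) take $a=\infty$. With the notation of Lemma \ref{count} put $t=2t_1+2t_0/(\delta\lambda)$. Then $t\le\frac14$, and since $\lambda\ge\eta^{-2}$,
\begin{equation}\label{err}
 \frac9{\delta\eta}+\frac{5Mt}\eta=\frac9{\delta\eta}+\frac{120}{\eta^2}+\frac{3000\,S}{\delta\eta\lambda}\le\mathcal E .
\end{equation}
Given $v\in\PP(t)$, take $v'$ from the corresponding part of Lemma \ref{push} and put
\[
 v^*=v_1+\lambda^{-1}(v_0/\delta+v').
\]
Since $\lambda\ge2$, we again have $v^*\in\PP(t)$. By \eqref{mean}, every element of $\PP(t)$ has mean value at most $t(\log R+\frac12)\le\frac38$ on $\cD$.

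(a) Where $v_1<1$, Lemmas \ref{push} and \ref{count} and \eqref{err} give
\[
 \LL(1-v)^+=n(1,\cdot)-\LL\min(1,v)\ge\lambda-v_0/\delta-v'\ge\lambda(1-v^*).
\]
Where $v_1\ge1$ we have $v^*\ge1$. Hence $\LL(1-v)^+\ge\lambda(1-v^*)^+$ on all of $\cD$. Starting from $v=0$, induction gives $\LL^n1\ge\lambda^n(1-v^{(n)})^+$ with $v^{(n)}\in\PP(t)$. Thus $V_n(\cD)\ge\frac58\pi\lambda^n$.

(b) Now $v_1=0$, and in the same way $\LL(1+v)\le\lambda+v_0/\delta+v'=\lambda(1+v^*)$. Thus $V_n(\cD)\le\frac{11}8\pi\lambda^n$.
\end{proof}

\section{Expanding sets and iterated function systems}

In this section $f$ is transcendental, and we assume that $h(r)\to\infty$. Corollary \ref{order} will show that this always holds. We link compact sets of large entropy into one infinite iterated function system. Finite systems were used in \cite{CF,Wendt}, and countable Markov chains in \cite{ABFP2}.

\begin{notation}
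$J$ is the Julia set of $f$ in $\C$. It is perfect. A {\bf branch of length} $n\ge1$ is a holomorphic map $\varphi$ on a disc with $f^n\circ\varphi=\mathrm{id}$. Different branches of the same length on the same disc have disjoint images. Let $Z$ be the countable set consisting of the forward orbits of the critical points and of the points with finite backward orbit.
\end{notation}

If an open set $V$ meets $J$ and $y\in\C$ has infinite backward orbit, then $y\in f^\ell(V)$ for all large $\ell$. This is the blowing-up property, see \cite{Bergweiler,RS}. Consequently:
\begin{enumerate}
\item[(B)] If $y\in\C\setminus Z$ and the open set $V$ meets $J$, then for every large $\ell$ some branch of length $\ell$ maps a disc about $y$ into $V$.
\end{enumerate}

A compact invariant set $Y\subseteq\C$ is {\bf expanding} if $|(f^N)'|>1$ on $Y$ for some $N$. Then $Y\subseteq J$, and there are $c>0$ and $\vartheta<1$ such that the following holds for all small $\rho>0$: for $y\in Y$ and $n\ge1$ there is a branch $\varphi_{y,n}$ of length $n$ on $B(f^n(y),2\rho)$ which sends $f^n(y)$ to $y$ and satisfies $|\varphi_{y,n}'|\le c\vartheta^n$.

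\begin{theorem}[Katok's theorem, {\cite[Theorem 11.6.1]{PU}}]
Let $f$ be holomorphic near a compact invariant set carrying an ergodic invariant probability measure $\mu$ with positive Lyapunov exponent. For every $\epsilon>0$ there is an expanding set $Y$ with $h(f|_Y)\ge h_\mu(f)-\epsilon$.
\end{theorem}

By Ruelle's inequality, an ergodic measure of positive entropy has positive exponent \cite{PU}. So the variational principle on $K_r$ shows that $f$ has expanding sets of arbitrarily large entropy.

\begin{lemma}\label{branches}
There is a disc $U=B(x,\rho_0)$ with $x\in J$ and the following property. For every open set $V$ meeting $J$ and every $k>0$ there are $n\in\N$ and at least $e^{kn}$ branches $U\to V$ of length $n$.
\end{lemma}

\begin{proof}
An expanding set of positive entropy is uncountable, so it contains a point $y_0\notin Z$. Let $x$ be an accumulation point of the orbit of $y_0$, and let $\rho_0$ be an admissible $\rho$ for this set. Suitable branches $\varphi_{y_0,n}$ map $U$ into arbitrarily small neighbourhoods of $y_0$. By (B), there is therefore a branch from $U$ into every open set meeting $J$.

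Now let $Y$ be expanding with $h(f|_Y)>k+1$. By (B), $Y\setminus Z$ is covered by countably many compact sets $Y'\subseteq Y$, each lying in a disc $W$ with a branch $\psi:W\to V$. Bowen's entropy of subsets of $Y$ \cite{Bowen} equals $h(f|_Y)$ on $Y$ and vanishes on points. Its value on a countable union is the supremum of its values on the pieces, and it is at most the growth rate of separated subsets. Hence, for one such $Y'$, some $\epsilon>0$ and infinitely many $n$, there is an $(n,\epsilon)$-separated set $F_n\subseteq Y'$ with $|F_n|\ge e^{(k+1)n}$.

Choose an admissible $\rho$ for $Y$ with $2c\rho<\epsilon$, and cover $Y$ by $N$ discs of radius $\rho$ centred on $Y$. For one of them, say $D$, and infinitely many $n$, at least $|F_n|/N$ points $y\in F_n$ have $f^n(y)\in D$. Their branches $\varphi_{y,n}|_D$ are different, since equality for $y,y'$ would give $|f^j(y)-f^j(y')|\le2c\rho$ for all $j<n$. For large $n$ they map $D$ into $W$. Fix a branch $\chi:U\to D$. The maps $\psi\circ\varphi_{y,n}\circ\chi$ are at least $e^{(k+1)n}/N$ different branches $U\to V$ of a common length $n+O(1)$. Take $n$ large.
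\end{proof}

\begin{proposition}\label{tower}
There are uncountably many mixing $f$-invariant Borel probability measures with infinite entropy and support $J$.
\end{proposition}

\begin{proof}
Let $O_1,O_2,\dots$ be the discs with rational centre and radius that meet $J$. Choose pairwise disjoint discs $D_{-1},D_0,D_1,\dots$ in $B(x,\rho_0/2)$ that meet $J$.

Let $k\ge1$. By (B) there are a disc $W\subseteq O_k$ meeting $J$ and a branch $W\to D_k$, of length $\ell_k$ say. Precompose it with the branches $U\to W$ that Lemma \ref{branches} gives for the exponent $k(\ell_k+1)$. We obtain a finite family $\mathcal F_k$ of at least $e^{kn_k}$ branches $\varphi:U\to D_k$ of a common length $n_k>\ell_k$, with $f^{\ell_k}(\varphi(U))\subseteq O_k$. Similarly, (B) with two consecutive values of $\ell$ gives branches $U\to D_{-1}$ and $U\to D_0$ whose lengths differ by one.

Denote all these branches by $\varphi_i$, $i\in I$, and their lengths by $\tau_i$. They have disjoint images and contract the hyperbolic metric of $U$ uniformly. So the address map
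\[
 \Phi:I^\N\to J,\qquad\Phi(\mathbf i)=\lim_{n\to\infty}\varphi_{i_1}\circ\dots\circ\varphi_{i_n}(x),
\]
is continuous and injective, and $f^{\tau_{i_1}}(\Phi(i_1,i_2,\dots))=\Phi(i_2,i_3,\dots)$.

Let $0<b<\frac12$. Distribute the weight $b/(k^2n_k)$ evenly on $\mathcal F_k$, and the remaining weight evenly on the two extra branches. This gives a positive probability vector $(\pi_i)$ with
\[
 \sum_i\pi_i\tau_i<\infty,\qquad-\sum_i\pi_i\log\pi_i\ge\sum_k\frac b{k^2n_k}\,kn_k=\infty .
\]
Let $\mathbb P_b$ be the Bernoulli measure on $I^\N$ with these weights. Consider the tower $\{(\mathbf i,j):0\le j<\tau_{i_1}\}$ over the shift, with its invariant probability measure. It is an irreducible, positive recurrent Markov chain, and it is aperiodic because two of the lengths differ by one. So it is mixing. By Abramov's formula \cite{Abramov} its entropy is $-\sum\pi_i\log\pi_i/\sum\pi_i\tau_i=\infty$.

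The map $(\mathbf i,j)\mapsto f^j(\Phi(\mathbf i))$ semiconjugates the tower to $f$, so the image measure $\mu_b$ is invariant and mixing. It is carried by $J$ and charges every $O_k$, so its support is $J$. The semiconjugacy is injective for each fixed $j$, hence countable-to-one. Thus the conditional measures on its fibres are atomic and the relative entropy is zero, so $h_{\mu_b}(f)=\infty$.

Finally, the measures $\Phi_*\mathbb P_b$ are mutually singular and $\Phi_*\mathbb P_b\ll\mu_b$. So only countably many values of $b$ can give the same $\mu_b$.
\end{proof}

\section{Two examples}

The examples in this section will show that the lower bounds of Theorem \ref{main} are sharp. In both of them the degree is split between two regions, and orbits can pass between these in one direction only.

\begin{lemma}\label{oneway}
Let $f=b+g^k$, where $g^k$ is the $k$-th power of $g$. Let $A,A'$ be compact sets such that $g$ is injective near each of them, $f(A')\cap A=\emptyset$, and $K_r$ lies in the interior of $A\cup A'$. Then $e^{h(r)}\le k$.
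\end{lemma}

\begin{proof}
Every point has at most $k$ preimages in each of $A$ and $A'$, and there are at most $n+1$ itineraries of length $n$. So $\LL_{A\cup A'}^n1\le(n+1)k^n$, and Proposition \ref{area}(b) applies.
\end{proof}

\begin{example}\label{half}
Let $k\ge3$, $s=13^{-k}$, $1/g=\frac12+4(z+s^2/z)$ and $f=g^k$. Then
\[
 d(1)=2k+1\quad\text{and}\quad e^{h(e)}\le k .
\]
Indeed, $|g|<1$ for $|z|\ge1$, so $f$ has $2k$ poles in the unit disc, and the argument principle gives $d(1)$. The function $g$ is injective on $|z|<s$ and on $|z|>s$. For $s/2\le|z|\le2s$ we have $|f|>(3/2)^k>e$, and for $2s\le|z|\le3$ we have $|f|>s$. So Lemma \ref{oneway} applies with $A=\cB(0,s/2)$ and $A'=\{2s\le|z|\le3\}$.
\end{example}

\begin{example}\label{square}
There is $c>0$ such that for all small $\delta$ some entire function satisfies
\[
 e^{h(1)}\le d(e^{-\delta})-c\delta^{-2}.
\]
Put $\tau=4\delta$, $b=1-\tau$, $\beta=1/\tau-1$, $k=\lfloor\tau^{-2}/10\rfloor$, and
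\[
 \zeta=x+iy=\frac{1+z-\tau}{1-z+\tau},\qquad g=(1-\zeta/\beta)e^\zeta,\qquad f=b+g^k .
\]
The point $z=b$ corresponds to $\zeta=\beta$. On $\cD$ we have $x\ge-\tau/2$ and $y^2\le1+2x/\tau$. Let $A=\cB(b,e^{-\beta/2})$ and $A'=\{z:|\zeta|\le2,\ x\ge-\tau\}$.

Suppose that $z,f(z)\in\cD$, so that $|g|^k\le2$. If $x\ge\beta/2$, then $|\zeta-\beta|\le2\beta e^{-\beta/2}$, and $z$ is an interior point of $A$. If $x<\beta/2$, then $x\le2/k$, because $\log|g|\ge x/2$ for $0\le x\le\beta/2$. In this case $z$ is an interior point of $A'$. The function $g$ is injective for $|\zeta-\beta|<\frac12$. It is also injective near $A'$, since $\log g=\zeta+O(\tau)$ for $|\zeta|\le3$. On $A'$ we have $|f-b|\ge e^{-4k\tau}>e^{-\beta/2}$. So the hypotheses of Lemma \ref{oneway} hold with $r=1$.

Next we count solutions of $f(z)=e^{i\theta}z$ in $B(0,e^{-\delta})$. For every $\theta$, Rouch\'e's theorem gives $k$ solutions with $|\zeta-\beta|<1$, and there $z=1-\tau+O(\tau^2)$. Now let $|\theta|\le\frac12$. For $|\zeta|\le\frac1{10}$ the function $e^{i\theta}z-b$ takes values in $B(-2,1)$, so it has a uniformly bounded logarithm $\ell$. For every integer $j$ with $|j|\le k/100$, Rouch\'e's theorem gives a solution of $\log g=(\ell+2\pi ij)/k$ with $|\zeta|<\frac1{10}$. These points are distinct solutions of $f(z)=e^{i\theta}z$. Taking real parts gives $x=O(\tau^2)$, hence $|z-\tau|=1+O(\tau^2)$. As $\operatorname{Re}(z-\tau)\le-\frac12$, we get $|z|^2\le1-\tau+O(\tau^2)<e^{-2\delta}$. So the mean number of solutions in $B(0,e^{-\delta})$ is at least $k+c\delta^{-2}$.

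The function $g$ is singular at $z=1+\tau$, but $\cD\cup A\cup A'$ lies in the half-plane $\operatorname{Re}z<1+\tau$. All the properties just verified persist when $g$ is replaced by a sufficiently good entire approximation on that half-plane. For the resulting entire $f$ we have $e^{h(1)}\le k$ and $d(e^{-\delta})\ge k+c\delta^{-2}$.
\end{example}

\section{The main result}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all $r>0$ and $0<\delta\le1$.
\begin{enumerate}
\item[(a)] If $f$ is a non-constant entire function, then
\[
 d(re^{-\delta})-C\delta^{-2}\ \le\ e^{h(r)}\ \le\ d(re^\delta)+C\delta^{-2}.
\]
\item[(b)] If $f$ is a non-constant meromorphic function and $n_*=\min_{a\in\cd}n(r,a)$, then
\[
 e^{h(r)}\ \ge\ \max\bigl\{n_*,\ d(re^{-\delta})-n_*-C\delta^{-2}\bigr\}\ \ge\ \tfrac12d(re^{-\delta})-C\delta^{-2}.
\]
\end{enumerate}
In the lower bound of (a), $C\delta^{-2}$ cannot be replaced by $o(\delta^{-2})$. In (b), $\frac12$ cannot be replaced by a larger number.
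\end{theorem}

\begin{proof}
Put $C=4\cdot17\cdot36\,C_0$. We begin with (b), which contains the lower bound of (a) because $n_*=0$ for entire $f$.

Since $\LL_{\cB(0,r)}1\ge n_*$, Proposition \ref{area}(a) gives $e^{h(r)}\ge n_*$. Let $r_0=re^{-\delta}$ and $d_0=d(r_0)$. We may now assume $n_*\le d_0/2$ and $d_0\ge C\delta^{-2}$, as otherwise nothing is left to prove.

Put $\eta_j=2^{-j}\delta/6$ and $r_{j+1}=r_je^{3\eta_j}$, so that $r_j<r$ for all $j$. Since $d(r)<\infty$, there is a least $j\ge0$ with $d(r_{j+1})\le4d(r_j)$. Then $d(r_j)\ge4^jd_0$, and hence
\[
 17C_0\eta_j^{-2}=4^{j-1}C\delta^{-2}\le d(r_j)/4 .
\]
So $\lambda:=d(r_j)-n_*-17C_0\eta_j^{-2}$ is at least $d(r_j)/4$. In particular $\lambda\ge C_0\eta_j^{-2}$ and $d(r_{j+1})\le16\lambda$.

Apply Proposition \ref{key}(a) at the radius $r_je^{\eta_j}$, with both parameters equal to $\eta_j$ and with a value $a$ for which $n(r,a)=n_*$. Here $R=r_{j+1}$ and $\mathcal E\le17C_0\eta_j^{-2}$. With Proposition \ref{area}(a) we get
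\[
 e^{h(r)}\ge\lambda\ge4^j\bigl(d_0-\tfrac14C\delta^{-2}\bigr)-n_*\ge d_0-n_*-C\delta^{-2}.
\]
This proves (b), since the maximum of two numbers is at least their mean.

For the upper bound let $\eta=\delta/3$. Apply Proposition \ref{key}(b) at the radius $re^\eta$, with both parameters equal to $\eta$ and with $\lambda=d(re^\delta)+2C_0\eta^{-2}$. Here $R=re^\delta$ and $\mathcal E\le2C_0\eta^{-2}$. Thus $\Lambda(re^\eta)\le\lambda$, and $e^{h(r)}\le\lambda$ by Proposition \ref{area}(b).

The last two assertions follow from Examples \ref{square} and \ref{half}.
\end{proof}

\begin{corollary}\label{order}
Let $f$ be a transcendental meromorphic function. Then $h(r)\to\infty$, and
\[
 \limsup_{r\to\infty}\frac{h(r)}{\log r}\qquad\text{and}\qquad\liminf_{r\to\infty}\frac{h(r)}{\log r}
\]
are the order and the lower order of $f$. If $f$ is entire and $T(r,f)\sim cr^\rho$ with $c,\rho>0$, then $e^{h(r)}\sim c\rho r^\rho$. For example, $h(r)=\log(r/\pi)+o(1)$ for $f(z)=e^z$.
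\end{corollary}

\begin{proof}
Theorem \ref{main}(b), Proposition \ref{area}(b) with $\Lambda(2r)\le\sup_wn(2r,w)$, and Proposition \ref{basic} give
\[
 \frac{T(r/e,f)}{2\log r}-O(1)\le e^{h(r)}\le T(2er,f)+O(1).
\]
This proves the first assertions. If $T(r,f)\sim cr^\rho$, then $d(r)\sim c\rho r^\rho$ by Proposition \ref{basic}(b) and monotonicity. In Theorem \ref{main}(a) let $r\to\infty$ and then $\delta\to0$.
\end{proof}

Together with Proposition \ref{tower} this yields the following.

\begin{corollary}\label{measure}
Every transcendental entire or meromorphic function has uncountably many mixing, hence ergodic, invariant probability measures of infinite entropy whose support is the Julia set.
\end{corollary}

Outside a small set of radii, $h$ and $d$ can be compared at the same radius. The proof is a variant of Borel's growth lemma.

\begin{theorem}\label{exc}
Let $f$ be a transcendental entire function and $\epsilon>0$. There is a set $F\subseteq[1,\infty[$ with $\int_Fdr/r<\infty$ such that
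\[
 e^{h(r)}=d(r)+O\bigl(\sqrt{d(r)}\,(\log d(r))^{1+\epsilon}\bigr)\qquad(r\to\infty,\ r\notin F).
\]
In particular $h(r)=\log d(r)+o(1)$ outside $F$.
\end{theorem}

\begin{proof}
Let $D(t)=d(e^t)$. For large $k$ put $\delta=2^{-k/2}$ and $\eta=k^{-1-\epsilon}$, and consider the bounded interval $I_k=\{t:2^k\le D(t)<2^{k+1}\}$. Discard the points within $3\eta$ of its ends. On the rest, the integral of $D(t+2\delta)-D(t-\delta)$ is at most $3\delta2^k=3/\delta$. After discarding a further set of measure at most $3\eta$, we therefore have
\[
 D(t+2\delta)-D(t-\delta)\le1/(\delta\eta).
\]
The discarded sets have finite total measure, since $\sum k^{-1-\epsilon}<\infty$.

For a remaining $t\in I_k$ let $r=e^t$ and $\lambda_\pm=d(r)\pm(5C_0+1)/(\delta\eta)$. For large $k$ we have $\lambda_\pm\ge C_0/(\delta\eta)$ and $d(re^{3\eta})\le4\lambda_\pm$. Proposition \ref{key} then applies with $\mathcal E\le5C_0/(\delta\eta)$ and $a=\infty$, and gives $\Lambda(r)\ge\lambda_-$ and $\Lambda(re^\delta)\le\lambda_+$. By Proposition \ref{area}, $\lambda_-\le e^{h(r)}\le\lambda_+$.
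\end{proof}

\begin{remarks}\
\begin{enumerate}
\item[(i)] Corollary \ref{order} gives $h(f)=\infty$ for every notion of entropy that dominates the entropy on compact invariant sets. So it contains the infinite entropy theorems of \cite{Wendt,BFP} and extends them to functions with poles. The proof uses neither the five islands theorem nor polynomial-like mappings.
\item[(ii)] We do not claim that the error terms in the upper bound of Theorem \ref{main}(a) and in Theorem \ref{exc} are optimal. For their three classes, the authors of \cite{ABFP2} also prove equidistribution of weighted preimages, which is not addressed here.
\end{enumerate}
\end{remarks}

\end{document}
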